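\documentclass[envcountsect,envcountsame,runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CF}{\mathcal F}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\aff}{\operatorname{aff}}

\begin{document}
\title{A Short Proof of Lower Bounds on Mixed-Integer Programs for Stable Set and Knapsack}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{A short proof of MIP lower bounds}
\institute{}
\maketitle

\begin{abstract}
Schade, Sinha \& Weltge showed that, for certain $n$-node graphs and $n$-item knapsack instances, mixed-integer formulations of size below $2^{cn/\log n}$ need $\Omega(n/\log^2 n)$ integer variables.
We give a short, elementary proof that also gains a logarithmic factor in both bounds: formulations of size up to $2^{cn}$ need $\Omega(n/\log n)$ integer variables.
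The same argument shows that $(1+1/n)$-approximate extended formulations of the stable set polytopes of our graphs have size $2^{\Omega(n)}$.

Given a formulation that is too small, we construct a feasible point whose value exceeds the optimum.
The construction uses an induction based on Bessel's inequality and a rounding step modulo an integer.
The only outside result needed is the existence of bounded-degree expanders.
\end{abstract}

\section{Introduction}

The obvious mixed-integer program (MIP) for a combinatorial problem may use far more integer variables than necessary.
For matchings in a complete graph, the textbook model has one for each edge, although one for each node is enough in a model of polynomial size~\cite{CWZ}.
One may ask whether similar savings are possible for the \emph{stable set problem}
\[
  \max\{w^\intercal x : x\in\{0,1\}^n,\ x_u+x_v\le 1 \text{ for every edge } uv\}
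\]
or the \emph{knapsack problem}
\[
  \max\{w^\intercal x : x\in\{0,1\}^n,\ a^\intercal x\le B\}.
\]
Schade, Sinha \& Weltge~\cite{SSW} proved that, in the worst case, at most a polylogarithmic factor can be saved.
The purpose of this paper is to give a simple proof of their theorem.

We work in their model.
A problem is a family $\CF$ of feasible subsets of a finite set $\CV$.
For a polyhedron $Q\subseteq\R^d$ and an affine map $\sigma:\R^d\to\R^k$, let
\[
  \Gamma(Q,\sigma)=\{p\in Q:\sigma(p)\in\Z^k\}.
\]
The pair $(Q,\sigma)$ is a \emph{MIP formulation} of the problem if there are points $p_S\in\Gamma(Q,\sigma)$ for $S\in\CF$, and affine functions $c_w:\R^d\to\R$ for $w\in\R^{\CV}$, such that for all $S$ and $w$,
\[
  c_w(p_S)=w(S)
  \qquad\text{and}\qquad
  \max_{p\in\Gamma(Q,\sigma)}c_w(p)=\max_{T\in\CF}w(T).
\]
Its \emph{size} is the number of facets of $Q$, and its number of \emph{integer variables} is $k$.

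\begin{theorem}\label{thmMain}
For some constant $c>0$, there is an infinite family of graphs, and one of knapsack instances, with the following property.
If a member has $n$ nodes or $n$ items, respectively, then all its MIP formulations of size at most $2^{cn}$ have $\Omega(n/\log n)$ integer variables.
\end{theorem}

This contains the main theorem of~\cite{SSW}, which gives $\Omega(n/\log^2 n)$ integer variables for sizes below $2^{cn/\log n}$.
That result is derived from a bound for linear programs.
An \emph{$\alpha$-approximate extended formulation} of a polytope $P$ is a polyhedron $Q$ together with an affine map $\pi$ such that $P\subseteq\pi(Q)\subseteq\alpha P$.
Its size is again the number of facets of $Q$.
The bound in~\cite{SSW} is $2^{\Omega(n/\log n)}$ for $\alpha=1+\eps/n$ and some constant $\eps>0$.
We obtain it in a stronger form as well.

\begin{theorem}\label{thmEF}
For the $n$-node graphs of Theorem~\ref{thmMain}, every $(1+1/n)$-approximate extended formulation of the stable set polytope has size $2^{\Omega(n)}$.
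\end{theorem}

The proof in~\cite{SSW} extends the argument of G\"o\"os, Jain \& Watson~\cite{GJW}, who treated exact extended formulations and conjectured that the logarithm in their exponent is unnecessary.
It bounds the nonnegative rank of a slack matrix using edge-disjoint routing in expanders, information theory, random walks on a special gadget, and intersecting families.
It then passes to MIPs through a theorem of Cevallos, Weltge \& Zenklusen~\cite{CWZ}, which rests on the flatness theorem.
We need none of these tools.
The rank bound is replaced by one inequality with a direct inductive proof (Lemma~\ref{lemSample}), and the passage to MIPs by rounding $k+1$ numbers (Lemma~\ref{lemRound}).

Several ingredients come from earlier work.
Our graphs are those of~\cite{GJW,SSW}, that is, conflict graphs~\cite{FGLSS} built from Tseitin's parity contradiction, except that we use the index gadget~\cite{RM}.
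The polynomial in Section~\ref{secPoly} is the pseudo-density of Grigoriev~\cite{Gri}; see also Schoenebeck~\cite{Sch}.
Evaluating such an object on randomly sampled coordinates in order to fool a general relaxation is an idea of Chan, Lee, Raghavendra \& Steurer~\cite{CLRS} and Lee, Raghavendra \& Steurer~\cite{LRS}.
Decompositions into nonnegative combinations of subcubes, which underlie Lemma~\ref{lemSample}, appear in~\cite{GLMWZ,KMR} for gadgets whose size grows with $n$.
Grouping integer points by residues is also familiar, from the midpoint lemma of Lubin, Vielma \& Zadik~\cite{LVZ} and the algorithm of Dadush, Eisenbrand \& Rothvo{\ss}~\cite{DER}.

Two recent papers prove strong bounds for semidefinite formulations: Kothari \& Lin~\cite{KL} for constraint satisfaction problems, and OpenAI~\cite{OAI} for matchings.
The product averaging theorem of~\cite{OAI} is the closest relative of Lemma~\ref{lemSample} that we know.
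It too processes constant-size blocks one at a time, splits into branches at each step, and controls the unwanted branches by a variance bound.
It does so for matrix-valued sums of squares, using spectral projections and a fourth-order potential.
Lemma~\ref{lemSample} can be viewed as a scalar counterpart, in which the splitting amounts to taking positive and negative parts.
The methods of~\cite{OAI} may well yield Theorem~\ref{thmEF} too; our emphasis is on the brevity of the argument.

\paragraph{Structure.}
Section~\ref{secInstances} defines the graphs and reduces both theorems to a single statement.
Section~\ref{secStrategy} proves that statement from a proposition on signed weights, which is established in Section~\ref{secProof}.
The reduction to knapsack is in Appendix~\ref{secKnapsack}.

\section{Instances}\label{secInstances}

\subsection{Graph family}

Let $G=(V,E)$ be a connected graph with an odd number $N\ge3$ of nodes and maximum degree at most $\Delta$, and let $b$ be a positive integer.
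Both $\Delta$ and $b$ are constants, fixed in Section~\ref{secChoice}.
For $U\subseteq V$, let $\delta(U)$ be the set of edges with exactly one end in $U$.
We abbreviate $\{v\}$ to $v$.

A \emph{color} is a vector in $\{\pm1\}^b$, and $X=(\{\pm1\}^b)^E$ is the set of edge colorings of $G$.
The graph $H$ has a node $(v,\xi)$ for every $v\in V$ and every coloring $\xi$ of $\delta(v)$.
Two nodes of $H$ are adjacent if they give different colors to some edge of $G$.
The number $n$ of nodes of $H$ satisfies $2N\le n\le 2^{b\Delta}N$, and $H$ has bounded degree.

Each $x\in X$ defines the stable set
\[
  S_x=\{(v,x|_{\delta(v)}):v\in V\}.
\]
The partial colorings in any stable set of $H$ have a common extension, so every stable set is contained in some $S_x$.

\subsection{Gadget and objective functions}

Let $Y=[b]^E$.
An element $y\in Y$ selects one entry from the color of each edge.
For $x\in X$, we collect the selected entries in the vector $x[y]\in\{\pm1\}^E$ given by $x[y]_e=x_e(y_e)$.
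Define
\[
  \chi_U(z)=\prod_{e\in\delta(U)}z_e
  \qquad\text{and}\qquad
  \odd(z)=\sum_{v\in V}\frac{1-\chi_v(z)}{2}.
\]
For $z\in\{\pm1\}^E$, the number $\odd(z)$ counts the nodes $v$ with $\chi_v(z)=-1$.
It is even because $\prod_v\chi_v(z)=\prod_e z_e^2=1$.
Since $N$ is odd, $0\le\odd(z)\le N-1$.

For $y\in Y$, give the node $(v,\xi)$ of $H$ the weight $w_y(v,\xi)=1$ if $\prod_{e\in\delta(v)}\xi_e(y_e)=-1$, and weight $0$ otherwise.
Then
\begin{equation}\label{eqWeights}
  w_y(S_x)=\odd(x[y])
  \qquad\text{and}\qquad
  w_y(S)\le N-1 \ \text{ for every stable set } S.
\end{equation}

\subsection{Choice of $G$}\label{secChoice}

There are constants $\Delta$ and $h>0$ such that, for infinitely many odd $N$, some $N$-node graph $G$ of maximum degree at most $\Delta$ satisfies
\begin{equation}\label{eqExpand}
  |\delta(U)|\ge h|U| \qquad\text{whenever } |U|\le N/2.
\end{equation}
For example, take the Margulis expanders on $\Z_t\times\Z_t$ with $t$ odd~\cite[\S8]{HLW}, delete loops and merge parallel edges.
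From now on $G$ is such a graph, and $b$ is a constant with
\begin{equation}\label{eqB}
  b^{h/8}\ge 16\cdot 3^{\Delta}.
\end{equation}
Everything will follow from the next statement.

\begin{theorem}\label{thmCore}
Let $Q\subseteq\R^d$ be a polyhedron with $m$ facets, let $\sigma:\R^d\to\R^k$ be affine, and let $\Gamma=\Gamma(Q,\sigma)$.
Suppose that there are points $p_x\in\Gamma$ for $x\in X$ and affine functions $c_y$ for $y\in Y$ such that
\[
  c_y(p_x)=\odd(x[y])
  \qquad\text{and}\qquad
  c_y(p)\le N-\tfrac12
\]
for all $x\in X$, $y\in Y$ and $p\in\Gamma$.
Then $(m+1)\bigl(4N(k+1)\bigr)^k>2^N$.
\end{theorem}

By~\eqref{eqWeights}, a MIP formulation of the stable set problem on $H$ satisfies the hypothesis with $p_x=p_{S_x}$ and $c_y=c_{w_y}$.
If $m\le2^{N/2}$, we obtain
\[
  k\log_2\bigl(4N(k+1)\bigr)>N/2-1,
\]
and hence $k=\Omega(N/\log N)$.
As $n=\Theta(N)$, this is Theorem~\ref{thmMain} for stable sets.

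For Theorem~\ref{thmEF}, let $(Q,\pi)$ be a $(1+1/n)$-approximate extended formulation, and take $k=0$, so that $\Gamma=Q$.
Let $p_x\in Q$ be a preimage of the characteristic vector of $S_x$, and let $c_y(p)=w_y^\intercal\pi(p)$.
On $Q$ we have $c_y\le(1+1/n)(N-1)\le N-\frac12$, since $n\ge2N$.
Theorem~\ref{thmCore} gives $m\ge2^N=2^{\Omega(n)}$.

\section{Proof strategy}\label{secStrategy}

We look for a point of $\Gamma$ at which some $c_y$ exceeds $N-\frac12$.
We first find a point of $Q$ with value close to $N$, and then move it slightly to meet the integrality constraints.

\subsection{Signed weights}

No convex combination of the points $p_x$ has value above $N-1$, so we use affine combinations.
The following proposition provides coefficients that a given list of nonnegativity tests cannot tell apart from a probability distribution.

\begin{proposition}\label{propWeights}
Let $\Phi$ be a family of at most $2^N$ functions $X\to\R_{\ge0}$, none of them identically zero.
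Then there are $y\in Y$ and $\lambda:X\to\R$ such that $\sum_x\lambda(x)=1$,
\[
  \sum_x\lambda(x)f(x)>0 \ \text{ for all } f\in\Phi,
  \quad\text{and}\quad
  \sum_x\lambda(x)\odd(x[y])>N-\tfrac14 .
\]
\end{proposition}

\subsection{Rounding}

\begin{lemma}\label{lemRound}
Let $q>k$ be an integer, and let $C\subseteq\Gamma$ be a set of points whose images under $\sigma$ are congruent modulo $q$ in every coordinate.
For every $p\in Q\cap\aff(C)$, the set $\Gamma$ contains a convex combination of $p$ and points of $C$ in which $p$ has coefficient $1-k/q$.
\end{lemma}
\begin{proof}
The point $\sigma(p)$ lies in the affine hull of $\sigma(C)\subseteq\R^k$.
Hence there are $p_0,\dots,p_k\in C$, not necessarily distinct, and real numbers $\alpha_i$ with sum $1$ such that $\sigma(p)=\sum_{i=0}^k\alpha_i\sigma(p_i)$.
Since
\[
  \sum_{i=0}^k\lceil(q-k)\alpha_i\rceil<(q-k)+(k+1)=q+1,
\]
there are integers $r_i\ge(q-k)\alpha_i$, possibly negative, with sum $q$.
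The point
\[
  p^*=\frac{q-k}{q}\,p+\sum_{i=0}^k\frac{r_i-(q-k)\alpha_i}{q}\,p_i
\]
is a convex combination of points of $Q$, and so lies in $Q$.
Moreover,
\[
  \sigma(p^*)=\sum_{i=0}^k\frac{r_i}{q}\,\sigma(p_i)
  =\sigma(p_0)+\sum_{i=0}^k r_i\,\frac{\sigma(p_i)-\sigma(p_0)}{q}
\]
is integral. \qed
\end{proof}

\subsection{Main argument}

We now prove Theorem~\ref{thmCore}.
Set $q=4N(k+1)$ and suppose that $(m+1)q^k\le2^N$.
Write
\[
  Q=\{p\in\aff(Q):s_1(p)\ge0,\dots,s_m(p)\ge0\}
\]
with affine functions $s_i$, and let $s_0=1$.
Partition $X$ into at most $q^k$ nonempty classes according to $\sigma(p_x)$ modulo $q$.
Apply Proposition~\ref{propWeights} to the functions
\[
  x\mapsto \mathbf 1_A(x)\,s_i(p_x)
  \qquad (A \text{ a class},\ 0\le i\le m),
\]
leaving out those that are identically zero.
This yields $y$ and $\lambda$.

The functions with $i=0$ show that $\lambda(A)=\sum_{x\in A}\lambda(x)$ is positive for every class $A$.
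We may therefore form the affine combination
\[
  \bar p_A=\frac1{\lambda(A)}\sum_{x\in A}\lambda(x)\,p_x .
\]
The functions with $i\ge1$ show that $s_i(\bar p_A)\ge0$, so $\bar p_A\in Q$.
The positive numbers $\lambda(A)$ sum to $1$, and
\[
  \sum_A\lambda(A)\,c_y(\bar p_A)=\sum_x\lambda(x)\odd(x[y])>N-\tfrac14 .
\]
Thus $c_y(\bar p_A)>N-\frac14$ for some class $A$.
Apply Lemma~\ref{lemRound} to $\bar p_A$ and $C=\{p_x:x\in A\}$.
Since $c_y\ge0$ on $C$, the resulting point $p^*\in\Gamma$ satisfies
\[
  c_y(p^*)>\Bigl(1-\frac kq\Bigr)\Bigl(N-\frac14\Bigr)
  \ge N-\frac14-\frac{kN}{q}>N-\frac12 .
\]
This contradicts the hypothesis of Theorem~\ref{thmCore}. \qed

\section{Proof of Proposition~\ref{propWeights}}\label{secProof}

All expectations are taken with respect to uniform distributions, and $\|f\|=(\E f^2)^{1/2}$.
For $t\in\R$, let $t^+=\max\{t,0\}$ and $t^-=\max\{-t,0\}$.
Note that $(t_1+t_2)^-\le t_1^-+t_2^-$.
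For a vector $\rho$ with entries in $\{-1,0,1\}$, let $|\rho|$ be the number of its nonzero entries.
A polynomial is \emph{multilinear} if it is affine in each variable.

\subsection{A polynomial that pretends all nodes are odd}\label{secPoly}

Up to a tiny correction, $\lambda(x)$ will be $D(x[y])/|X|$, where $D$ is the multilinear polynomial
\[
  D(z)=\sum_{U\subseteq V,\ |U|<N/2}(-1)^{|U|}\chi_U(z).
\]

\begin{lemma}\label{lemPoly}
\begin{enumerate}
\item[(a)] For uniform $z\in\{\pm1\}^E$, we have $\E\,D(z)=1$ and $\E\,[D(z)\odd(z)]=N$.
\item[(b)] If $\rho\in\{-1,0,1\}^E$ and $|\rho|<hN/4$, then $D(\rho)\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) As $G$ is connected, two sets define the same cut only if they are equal or complementary.
So the $\chi_U$ with $|U|<N/2$ are distinct monomials, and hence orthonormal.
This gives $\E\,D=1$ and $\E\,[D\chi_v]=-1$ for every $v\in V$.
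The second identity now follows from the definition of $\odd$.

(b) Let $\CU$ be the family of sets $U$ such that $|U|<N/2$ and $\rho$ is nonzero on all of $\delta(U)$.
Only these sets contribute to $D(\rho)$.
By~\eqref{eqExpand}, each of them has $|U|\le|\rho|/h<N/4$.
Since $\delta(U\triangle U')=\delta(U)\triangle\delta(U')$, it follows that $\CU$ is a group under symmetric difference, and that $U\mapsto(-1)^{|U|}\chi_U(\rho)$ is a homomorphism from $\CU$ to $\{\pm1\}$.
Such a map is either constantly $1$ or takes both values equally often.
Hence $D(\rho)\in\{|\CU|,0\}$. \qed
\end{proof}

\subsection{Sampling one entry per edge}

The next lemma is the heart of the proof.
A biased sign is a mixture of a fair sign and a fixed sign, where the fixed sign has weight equal to the bias.
By Bessel's inequality, a random one of the $b$ entries of a color has small bias.
We use this for one edge after another, and each fixed sign costs a factor $b^{-1/2}$.

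\begin{lemma}\label{lemSample}
Let $I$ be a finite set, let $F:\R^I\to\R$ be multilinear, and let $f:(\{\pm1\}^b)^I\to\R_{\ge0}$.
Then, for uniform $x\in(\{\pm1\}^b)^I$ and $y\in[b]^I$,
\[
  \E_y\Bigl[\bigl(\E_x\,f(x)F(x[y])\bigr)^-\Bigr]
  \ \le\ \|f\|\sum_{\rho\in\{-1,0,1\}^I}b^{-|\rho|/2}\,F(\rho)^- .
\]
\end{lemma}
\begin{proof}
We use induction on $|I|$.
If $I=\emptyset$, then $f$ and $F$ are constants and equality holds.
Otherwise, split off one element of $I$, writing $x=(u,x')$ and $y=(j,y')$ with $u\in\{\pm1\}^b$ and $j\in[b]$.
Define the following functions of $x'$:
\begin{gather*}
  g=\E_u\,f(u,\cdot),\qquad g_j=\E_u\,u_jf(u,\cdot),\\
  f_{j,0}=g-|g_j|,\qquad f_{j,1}=g_j^+,\qquad f_{j,-1}=g_j^- .
\end{gather*}
Since $f\ge0$, we have $|g_j|\le g$, so the three functions $f_{j,\tau}$ are nonnegative.
Every affine function $\ell:\R\to\R$ satisfies
\[
  \E_u\,f(u,x')\,\ell(u_j)=\sum_{\tau\in\{-1,0,1\}}f_{j,\tau}(x')\,\ell(\tau),
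\]
because both sides equal $g(x')$ for $\ell(t)=1$ and $g_j(x')$ for $\ell(t)=t$.
Taking $\ell(t)=F(t,x'[y'])$ and averaging over $x'$ gives
\[
  \E_x\,f(x)F(x[y])=\sum_{\tau}\E_{x'}\,f_{j,\tau}(x')\,F(\tau,x'[y']).
\]
Now take negative parts and average over $y'$ and $j$.
As $f_{j,\tau}$ does not depend on $y'$, the induction hypothesis applies to $f_{j,\tau}$ and $F(\tau,\cdot)$, and yields
\[
  \E_y\Bigl[\bigl(\E_x\,f(x)F(x[y])\bigr)^-\Bigr]
  \le\sum_{\tau}\bigl(\E_j\|f_{j,\tau}\|\bigr)\sum_{\rho'}b^{-|\rho'|/2}\,F(\tau,\rho')^- .
\]
It remains to check that $\E_j\|f_{j,\tau}\|\le b^{-|\tau|/2}\|f\|$.
For $\tau=0$, we have $\|f_{j,0}\|\le\|g\|\le\|f\|$.
For $\tau=\pm1$, note that $u_1,\dots,u_b$ are orthonormal functions of $u$.
Bessel's inequality gives $\sum_j g_j(x')^2\le\E_u f(u,x')^2$ for every $x'$, and therefore
\[
  \bigl(\E_j\|f_{j,\tau}\|\bigr)^2\le\E_j\|g_j\|^2\le\|f\|^2/b .
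\]
This completes the induction. \qed
\end{proof}

\subsection{Correcting the errors}

Scale each $f\in\Phi$ so that its maximum is $1$, and choose $x_f\in X$ with $f(x_f)=1$.
Apply Lemma~\ref{lemSample} with $F=D$.
By Lemma~\ref{lemPoly}(b), only vectors with $|\rho|\ge hN/4$ contribute to the sum.
There are at most $3^{|E|}\le3^{\Delta N}$ of them, and each has $|D(\rho)|\le2^N$.
With~\eqref{eqB} we get
\[
  \E_y\Bigl[\bigl(\E_x\,f(x)D(x[y])\bigr)^-\Bigr]
  \le 3^{\Delta N}\cdot b^{-hN/8}\cdot2^N\le8^{-N}.
\]
Since $|\Phi|\le2^N$, we can fix one $y\in Y$ for which the numbers
\[
  \eps_f=\bigl(\E_x\,f(x)D(x[y])\bigr)^-+8^{-N}
\]
have sum $\eps=\sum_{f\in\Phi}\eps_f\le2\cdot4^{-N}$.
We repair the test $f$ by placing the extra weight $\eps_f$ on $x_f$:
\[
  \lambda(x)=\frac1{1+\eps}\Bigl(\frac{D(x[y])}{|X|}+\sum_{f\in\Phi:\ x_f=x}\eps_f\Bigr).
\]
For every $f\in\Phi$, we then have
\[
  (1+\eps)\sum_x\lambda(x)f(x)\ \ge\ \E_x\,f(x)D(x[y])+\eps_f\ >\ 0 .
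\]
If $x$ is uniform in $X$, then $x[y]$ is uniform in $\{\pm1\}^E$.
So Lemma~\ref{lemPoly}(a) gives $\sum_x\lambda(x)=1$ and, as $\odd\ge0$ and $N\ge3$,
\[
  \sum_x\lambda(x)\odd(x[y])\ \ge\ \frac N{1+\eps}\ \ge\ N-2N\cdot4^{-N}\ >\ N-\frac14 .
\]
This proves Proposition~\ref{propWeights}. \qed

\appendix
\section{Lower bounds for knapsack}\label{secKnapsack}

We use the encoding of Pokutta \& Van Vyve~\cite{PV}, in the form given in~\cite{SSW}.
Let $e_1,\dots,e_M$ be the edges of $H$.
The items are the $n$ nodes and the $M$ edges of $H$.
Since $H$ has bounded degree, there are $\Theta(N)$ items.
The sizes and the capacity are
\[
  a(e_j)=4^j,\qquad
  a(u)=\sum_{j:\ u\in e_j}4^j \ \text{ for } u\in V(H),\qquad
  B=\sum_{j=1}^M4^j .
\]
A set $T$ of items has size $a(T)=\sum_j t_j4^j$, where $t_j\in\{0,1,2,3\}$ counts how many of $e_j$ and its two ends lie in $T$.
By uniqueness of base-$4$ expansions, $a(T)=B$ if and only if every $t_j$ equals $1$.
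In that case $T\cap V(H)$ is stable.
Conversely, adding to $S_x$ all edges of $H$ that have no end in $S_x$ gives a set $T_x$ with $a(T_x)=B$.

Extend $w_y$ by zero to the edges of $H$, and let $w_y'=w_y+n\,a$.
By~\eqref{eqWeights}, we have $w_y'(T_x)=nB+\odd(x[y])$, and $w_y'(T)\le nB+N-1$ whenever $a(T)=B$.
Every other feasible set has $a(T)\le B-1$, and hence $w_y'(T)\le n+n(B-1)=nB$.

Consequently, every MIP formulation of this instance satisfies the hypothesis of Theorem~\ref{thmCore} with $p_x=p_{T_x}$ and $c_y=c_{w_y'}-nB$.
As in Section~\ref{secChoice}, size at most $2^{N/2}$ forces $\Omega(N/\log N)$ integer variables.
This proves Theorem~\ref{thmMain} for the knapsack problem. \qed

\end{document}
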